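\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\claim}[1]{\smallskip\noindent\textbf{Claim #1:}}

\begin{document}
\title{One-relator groups with torsion are profinitely rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

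\begin{abstract}
We show that a one-relator group with torsion is determined by its finite quotients among all finitely generated residually finite groups. The same is true of every torsion-free hyperbolic group that is locally quasiconvex and virtually compact special. This covers one-relator groups with negative immersions and hyperbolic limit groups.
\end{abstract}
\maketitle

\section{Introduction}
Recall that a finitely generated residually finite group $G$ is \textit{profinitely rigid} if every finitely generated residually finite group $H$ with the same finite quotients is isomorphic to $G$. Having the same finite quotients is equivalent to having isomorphic profinite completions, $\wh G\cong\wh H$. Profinite rigidity is related to the isomorphism problem in the way that conjugacy separability is related to the conjugacy problem. It is hard to establish, because nothing is assumed about the geometry of $H$. The first examples containing non-abelian free subgroups were some arithmetic lattices, found by Bridson, McReynolds, Reid and Spitler \cite{BMRS1,BMRS2}.

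More is known if $H$ is restricted. Fuchsian groups are distinguished from one another by their finite quotients \cite{BCR}, and so are lattices in $\mathrm{PSL}_2(\mathbb C)$ \cite{Xu}. Free and surface groups are distinguished from other limit groups \cite{Wil2,Wil3}; see \cite{AF,JSZ} for graphs of free groups with cyclic edge groups. A group with the finite quotients of a free or surface group is residually $p$ \cite{JZ2}, and if it has one relator then it is hyperbolic and virtually special \cite{Mo}.

One-relator groups with torsion have many finite quotients. Wise \cite{Wise} proved that they are virtually compact special, and Minasyan and Zalesskii \cite{MZ1} proved that their finite quotients separate conjugacy classes. Our main result says that these quotients determine the group itself. All one-relator groups below are finitely generated.

\begin{thm}\label{thm:main}
Every one-relator group with torsion is profinitely rigid.
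\end{thm}

We have not found this in the literature even under the assumption that $H$ is also a one-relator group with torsion. The proof applies to a larger class. Let $\LL$ be the class of hyperbolic groups that are virtually compact special and \textit{locally quasiconvex}, meaning that all finitely generated subgroups are quasiconvex.

\begin{thm}\label{thm:tf}
Every torsion-free group in $\LL$ is profinitely rigid.
\end{thm}

Some restriction on torsion is necessary, already for virtually cyclic groups \cite{Ba}.

\begin{cor}\label{cor}
The following groups are profinitely rigid: one-relator groups whose relator has primitivity rank different from $2$, hyperbolic limit groups, and hyperbolic fundamental groups of finite graphs of finitely generated free groups with cyclic edge groups.
\end{cor}

The corollary includes closed hyperbolic surface groups, and also free groups, for which the question is due to Remeslennikov.

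The proof has three stages. First we show that $H$ belongs to $\LL$. Next we show that every finitely generated one-ended subgroup of $G$ has the same closure as a subgroup of $H$, up to conjugacy. Finally we intersect one-ended subgroups to recover the JSJ decomposition of $G$ inside $H$. The main external tools are Kielak's fibring method \cite{Ki}, a theorem of Jaikin-Zapirain on subgroups of free groups \cite{JZ3}, and Linton's work on local quasiconvexity \cite{Li}.

\section{Background on locally quasiconvex special groups}\label{sec:backgr}
Throughout, $k$ is the field with two elements and $\Z_2$ is the ring of $2$-adic integers. For a group $G$ we write $I_G$ for the augmentation ideal, $e(G)$ for the Euler characteristic and $A(G)$ for the largest torsion-free abelian quotient. A bar denotes closure in a profinite completion. For profinite trees we refer to \cite{Ri}.

The class $\LL$ is closed under taking finitely generated subgroups and finite extensions. A one-relator group with torsion lies in $\LL$, by \cite{Ne}, \cite{Wise} and \cite[Thm.~1.4]{Li}. Its non-trivial elements of finite order have finite centralizers \cite{Ne}. It is the free product of a free group and a group that is finite cyclic or one-ended \cite{FKS}.

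Let $G\in\LL$ and let $A,B\leqslant G$ be finitely generated. We will use the following facts.
\begin{enumerate}
\item[(P1)] $A$ is a virtual retract, so $\ol A=\wh A$ \cite{HW}. The set $AB$ is separable and $\ol{A\cap B}=\ol A\cap\ol B$ \cite{Mi1,Mi3}. The subgroup $A$ has finite height, and $A\cap gBg^{-1}$ is infinite for only finitely many double cosets $AgB$ \cite{GMRS}.
\item[(P2)] $G$ is good, that is, $G$ and $\wh G$ have the same homology with finite coefficients, hence with profinite coefficients. If $G$ is torsion-free then so is $\wh G$, and the closures of a malnormal family of finitely generated subgroups form a malnormal family \cite{WZ}.
\item[(P3)] $G$ is hereditarily conjugacy separable \cite{MZ2}, so $C_{\wh G}(g)=\ol{C_G(g)}$ for $g\in G$ \cite{Mi2}. Every element of prime order in $\wh G$ is conjugate into $G$ \cite{BZ}.
\end{enumerate}

A group $L$ is \textit{RFRS} if it has a chain $L=L_0\geqslant L_1\geqslant\cdots$ of finite index normal subgroups, with trivial intersection, in which each $L_i/L_{i+1}$ is a quotient of $A(L_i)$. Virtually special groups are virtually RFRS \cite{Ag}. If $L$ is finitely generated and RFRS, then its group algebra over any field embeds in a canonical division ring $\DD=\DD_L$ \cite{JZ1}. For $N\leqslant L$ one has $\DD_N\subseteq\DD_L$, and elements from distinct cosets of $N$ are independent over $\DD_N$. For a locally free group, $\DD$ is defined as a direct limit. The ground field is $k$ unless we say otherwise. Three facts about $\DD$ are needed.
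\begin{enumerate}
\item[(D1)] The rank of a matrix over $\DD$ is at least the rank of its image in any field \cite{JZ1}. Over $\Q$, and for $L\neq1$, one has $\dim\DD\otimes I_L=1+b_1^{(2)}(L)$. Moreover $b_1^{(2)}(L)\geq\limsup b_1(L_i)/|L:L_i|$ \cite{LO}.
\item[(D2)] Let $L\ne1$ and let a square matrix over $kL$ be invertible over $\DD$. Then there are a finite index subgroup $V$ and an epimorphism $\chi\colon V\to\Z$ such that the matrix, viewed over $kV$, is invertible over the Novikov rings of both $\chi$ and $-\chi$. See \cite[Thm.~5.2]{Ki}, and \cite{JZ1,Fi} for positive characteristic.
\item[(D3)] Let $E\leqslant F$ be finitely generated free groups, and let $\WW$ be the span of $I_E$ in $\DD\otimes I_F$. Then the subgroup $E'=\{g\in F\mid g-1\in\WW\}$ has rank $\dim\WW$, and $I_F\cap\WW=kF\cdot I_{E'}$ \cite[\S3]{JZ3}.
\end{enumerate}

We also recall that an epimorphism $\tilde J\to J$ with kernel $Q$ satisfies
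\begin{equation}\label{eq:fox}
H_1(Q;k)=\ker\bigl(kJ\otimes_{\tilde J}I_{\tilde J}\to I_J\bigr).
\end{equation}
Finally, a finitely presented module over the group algebra of a finitely generated free group has a free submodule of finite codimension \cite{Le}. Over $k$ such a module is therefore residually finite.

\section{Some auxiliary facts}\label{sec:aux}

\begin{lemma}\label{lem:dc}
Let $G\in\LL$, let $A,B\leqslant G$ be finitely generated and let $x\in\wh G$. If $\ol A\cap x\ol Bx^{-1}$ is infinite then $x\in\ol A\,G\,\ol B$.
\end{lemma}

\begin{proof}
Suppose that $x\notin\ol AG\ol B$. Let $S$ be a finite set representing the double cosets $AgB$ for which $A\cap gBg^{-1}$ is infinite. By (P1) there is a torsion-free normal subgroup $N$ of finite index such that $x\notin ASB\ol N$, and such that $A\cap N$ and $B\cap N$ are each malnormal in $N$. Write $x=ng$ with $n\in\ol N$ and $g\in G$. The coset $Ng$ misses $ASB$, so $A\cap N$ and $gBg^{-1}\cap N$ form a malnormal family in $N$. By (P2), $\ol A\cap x\ol Bx^{-1}$ meets $\ol N$ trivially, and so it is finite.
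\end{proof}

The next lemma is a relative version of Kielak's argument. That infinite groups in $\LL$ are virtually free-by-cyclic was proved in \cite{FLS}. We need a statement that applies to groups not yet known to lie in $\LL$.

\begin{lemma}\label{lem:fib}
A non-trivial finitely generated RFRS group $L$ has a finite index subgroup $V$ which is an HNN-extension of a finitely generated group along two of its free factors. Let $N$ be the kernel of the associated map $V\to\Z$. Then $V\in\LL$ if and only if no non-trivial finitely generated subgroup of $N$ is normalized by an element of $V\setminus N$. In that case $N$ is free.
\end{lemma}

\begin{proof}
In a finite generating set $S$ choose a subset $S_0$ such that the elements $s-1$, $s\in S_0$, form a basis of $\DD\otimes I_L$. Call the edges of the Cayley graph labelled by $S_0$ blue, and the others red. There are $|S\setminus S_0|$ relators whose Fox matrix with respect to $S\setminus S_0$ is invertible over $\DD$. Take $V$ and $\chi$ from (D2), and extend $\chi$ to an equivariant height function on vertices and edges. Truncating the two inverse matrices shows that each red edge lies on a circuit of bounded length whose other red edges are strictly lower, and on another whose other red edges are strictly higher.

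Put $N=\ker\chi$, let $X$ be the quotient of the Cayley graph by $N$, and fix a large constant $c$. For $b-a$ large, take the red edges of $X$ with heights in $[a,b]$, the vertices with heights in $[a-c,b+c]$, and the blue edges between these vertices. Let $X_{a,b}$ be the component of this graph that contains the vertices of middle height, and let $N_{a,b}$ be the image of its fundamental group in $N$.

Replacing $b$ by $b+1$, or $a$ by $a-1$, adds one period of cells to $X_{a,b}$. The new red edges are redundant, because of the circuits above. Thus the new group is generated by $N_{a,b}$ and $r=|L:V|(|S_0|-1)$ further elements, and $d_{a,b}=\dim\DD\otimes I_{N_{a,b}}$ grows by at most $r$. On the other hand, the blue edges are independent over $\DD$ modulo the cycles of the Cayley graph, which gives $d_{a,b}\geq r(b-a)-O(1)$. Hence $d_{a,b}$ grows by exactly $r$ at each step once $b-a$ is large.

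Suppose now that $J=\langle E,g_1,\dots,g_n\rangle\leqslant L$ and $\dim\DD\otimes I_J=\dim\DD\otimes I_E+n$. Then the surjection $kJ\cdot I_E\oplus(kJ)^n\to I_J$ becomes bijective over $\DD$. Its domain is a direct sum of left ideals, so the map is injective. The kernel of $E*F_n\to J$ is free, and by \eqref{eq:fox} it is trivial. Applying this to the groups $N_{a,b}$, we see that $N$ is the free product of $E=N_{a,b}$ and the free group on all the further generators. So $V$ is the HNN-extension of $N_{a,b+1}$ along its free factors $N_{a,b}$ and $N_{a+1,b+1}$.

If $V\in\LL$, the condition on normalizers follows from (P1). Conversely, assume this condition. The group $V$ permutes the finitely many conjugacy classes of non-cyclic indecomposable free factors of $N$, so there are none, and $N$ is free. By \cite[Cor.~1.2]{Li}, a finitely generated free-by-cyclic group whose monodromy has no non-trivial periodic finitely generated free factor is hyperbolic and locally quasiconvex. The splitting above is then quasiconvex, so $V$ is virtually compact special by \cite{Wise}.
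\end{proof}

The following splitting is our main tool. It allows us to kill second homology near any chosen set of vertices, by a character supported on those vertices.

\begin{lemma}\label{lem:abs}
Every infinite group in $\LL$ has a finite index subgroup $G$ which is the fundamental group of a finite graph of finitely generated free groups with the following properties.
\begin{enumerate}
\item[(a)] At each vertex the incident edge groups form a malnormal family.
\item[(b)] The graph maps onto an oriented triangle. At each vertex the groups of the incoming edges form a free factor system, and so do the groups of the outgoing edges.
\item[(c)] Each vertex group has a homomorphism $\omega_v\colon G_v\to\Z$, vanishing on the incident edge groups, such that
\[\textstyle\bigoplus_{e\ni v}H_1(G_e;M\otimes k(z))\longrightarrow H_1(G_v;M\otimes k(z))\]
is injective for every finite $kG_v$-module $M$. Here $g$ acts on $k(z)$ by $z^{\omega_v(g)}$.
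\end{enumerate}
These properties pass to finite index subgroups of $G$.
\end{lemma}

\begin{proof}
The last assertion follows by inducing modules. Take $V$ from Lemma~\ref{lem:fib}, with edge group $E$ and stable letter $t$. If $E=1$, pass to the threefold cyclic cover and put $\omega_v=0$. So let $E\neq1$. Put $E_j=t^jEt^{-j}$ and $W_{a,b}=\langle E_a,\dots,E_b\rangle$; these are free factors of $N$. By finite height, $V$ acts acylindrically on its Bass--Serre tree. The quotient of this tree by $N$ is a line, so the edges have levels in $\Z$.

We first show that $I_{E_0}$ and $I_{E_m}$ span independent subspaces of $\DD\otimes I_{W_{0,m}}$ for large $m$. Otherwise (D3) gives a subgroup $J\leqslant N$ of rank less than $2\operatorname{rank}E$ containing $E_0$ and $E_m$. Consider the forest of edges with non-trivial stabilizer in $J$. The stabilizers of its components form a free factor system of $J$. By acylindrical accessibility \cite{We}, the minimal subtree of each of them has a bounded number of orbits of edges. By acylindricity, the whole component lies within bounded distance of that subtree. So each component meets a bounded number of levels. For large $m$, therefore, $E_0$ and $E_m$ lie in non-conjugate members of the system. Each of these two members has rank at least $\operatorname{rank}E$, a contradiction.

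Fix a large $m$ and put $W=W_{0,3m}$ and $W'=W_{m,2m}$. By acylindricity, $\{E_0,E_{3m}\}$ is a malnormal family in $W$, and $W'$ meets its conjugates trivially. Kill sufficiently deep finite index normal subgroups of $E_0$ and $E_{3m}$. The resulting quotient $W^*$ of $W$ is virtually special by the malnormal special quotient theorem \cite{Wise}, and $W'$ embeds in it \cite[\S4]{AGM}.

The matrix of the map $kW'\cdot I_{E_m}\oplus kW'\cdot I_{E_{2m}}\to I_{W'}$ has a maximal square submatrix that is invertible over $\DD$. Apply (D2) to this submatrix in an RFRS subgroup of finite index in $W^*$, and pull back. We obtain a finite index subgroup $W_1\leqslant W$ and a homomorphism $\omega\colon W_1\to\Z$. It vanishes on all conjugates of $E_0$ and $E_{3m}$, intersected with $W_1$, since these have finite image in $W^*$. If a matrix over the group algebra of a subgroup is invertible over a Novikov ring, then it is invertible over the Novikov ring of that subgroup, as one sees by discarding the other terms of the inverse. Hence, for $\MM=\operatorname{Ind}_{W_1}^W M((z))$ with $M$ finite, the subspaces $\MM\otimes I_{E_m}$ and $\MM\otimes I_{E_{2m}}$ of $\MM\otimes I_{W'}$ meet trivially.

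The space $\MM\otimes I_W$ is the amalgam of $\MM\otimes I_{W_{0,m}}$, $\MM\otimes I_{W'}$ and $\MM\otimes I_{W_{2m,3m}}$ along those two subspaces. So $\MM\otimes I_{E_0}$ and $\MM\otimes I_{E_{3m}}$ meet trivially in it. This is (c) for $W_1$. The subgroup $N\langle t^{9m}\rangle$ is a triangle of copies of $W$. Let $G$ be a finite index normal subgroup of $V$ inside it with $G\cap W\leqslant W_1$.
\end{proof}

Let $V$ be the fundamental group of a finite graph of finitely generated free groups, and let $V'$ be that of a connected subgraph, which may be empty. The relative homology $H_i(V,V';\MM)$ vanishes for $i\geq3$, and
\begin{equation}\label{eq:MV}
H_2(V,V';\MM)=\ker\Bigl(\textstyle\bigoplus_eH_1(V_e;\MM)\to\bigoplus_vH_1(V_v;\MM)\Bigr),
\end{equation}
where the sums are over the edges and vertices outside the subgraph. For a continuous homomorphism $\xi\colon\wh V\to\Z_2$ with image $Z$, let $\KK_\xi$ be the field of fractions of the domain $k[[Z]]$.

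\begin{lemma}\label{lem:lim}
If $H_2(V,V';M\otimes\KK_\xi)=0$ for all finite $kV$-modules $M$, then $H_2(V,V';k[[\wh V/\Delta]])=0$ for every closed subgroup $\Delta\leqslant\ker\xi$.
\end{lemma}

\begin{proof}
The functor \eqref{eq:MV} is left exact and commutes with inverse limits. The module $k[[\wh V/\Delta]]$ is the inverse limit of the modules $k[[\wh V/\Delta(U\cap\ker\xi)]]$, where $U$ is open and normal. Each of these embeds in $k[\wh V/U]\otimes k[[Z]]$.
\end{proof}

\begin{lemma}\label{lem:iso}
Let $G$ be as in Lemma~\ref{lem:abs} and let $K\leqslant G$ be finitely generated and one-ended. Then there are a finite index subgroup $V\geqslant K$ and a homomorphism $\chi\colon V\to\Z$, vanishing on $K$, such that
\[H_2(K;k[[\wh V/\Delta]])\longrightarrow H_2(V;k[[\wh V/\Delta]])=H_2(\Delta;k)\]
is bijective for every closed subgroup $\Delta$ of the kernel of $\chi\colon\wh V\to\Z_2$.
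\end{lemma}

\begin{proof}
Let $T$ be the Bass--Serre tree of $G$ and $T_K$ the minimal subtree of $K$. For each orbit of edges $e$ of $T_K$, choose a finite index subgroup $E_e\leqslant G_e$ having $K_e$ as a free factor. Suppose that these subgroups are deep enough. Then, by (a) and the combination theorem \cite{MP}, at each vertex $K_v$ and the groups $E_e$ generate their amalgam over the groups $K_e$. This amalgam meets $G_e$ in $E_e$, and it does not merge distinct $K_v$-orbits of edges of $T_K$. By Marshall Hall's theorem and (P1), it is a free factor of a finite index subgroup $F_v\leqslant G_v$ with the same two properties.

The groups $F_v$ and $E_e$ form a graph of groups which immerses in that of $G$. Its fundamental group $V'\leqslant G$ is the free product of $K$ and a free group. The $1$-neighbourhood of $V'T_K$ is finite modulo $V'$. By (P1) there is a finite index subgroup $V\geqslant V'$ such that this finite graph embeds in $V\backslash T$ and $V\cap G_v=F_v$. Thus $V'$ is carried by a subgraph, and every edge outside the subgraph has an endpoint outside it.

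Let $\chi$ equal $\omega_v$ on the vertex groups outside the subgraph, and let it vanish on $V'$. By (c) and \eqref{eq:MV}, Lemma~\ref{lem:lim} applies. It remains to note that $K$ and $V'$ have the same second homology with any coefficients.
\end{proof}

For a torsion-free group $K\in\LL$ put $\JJ(K)=\varinjlim H_2(K_0;k)$. The limit is taken over the finite index subgroups $K_0$, along the transfer maps. By (P2), this $\wh K$-module depends only on $\wh K$.

\begin{lemma}\label{lem:end}
If $K\in\LL$ is torsion-free and one-ended, then $\JJ(K)\neq0$, and every endomorphism of $\JJ(K)$ commuting with a finite index subgroup of $K$ is a scalar.
\end{lemma}

\begin{proof}
We may assume that $K$ splits as in Lemma~\ref{lem:abs}, with non-trivial edge groups, and that the endomorphism commutes with $K$. It suffices to prove that $H^1(K;k[[\wh K]])=0$. Indeed, $k$ has a finite free resolution of length two over $k[[\wh K]]$. Its dual is then a resolution of $H^2(K;k[[\wh K]])$, so this module has the same endomorphism ring as $k$; and $\JJ(K)$ is its Pontryagin dual.

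Dually, we must show that for a finite $kK$-module $M$, every class $y\in H_1(K;M)$ dies in some finite module containing $M$. Put $D=H^2(K;kK)$. As $K$ is one-ended, $H_1(K;M)=\operatorname{Ext}^1(D,M)$. So $y$ defines an extension $0\to M\to\MM\to D\to0$, and $y$ dies in $\MM$. We will map $\MM$ to a finite module, injectively on $M$.

For a vertex or edge $x$ of the Bass--Serre tree, let $\CC_x=H^1(K_x;kK_x)$. This is the space of continuous functions $\partial K_x\to k$ modulo constants. By Mayer--Vietoris, $D$ is the cokernel of the restriction map $\bigoplus\CC_v\to\bigoplus\CC_e$. Hence the kernel of $\CC_e\to D$ is $\CC_e^++\CC_e^-$. Here $\CC_e^\pm$ consists of the functions that extend to a compatible family of functions, almost all constant, over the vertices on one side of $e$.

Each $\CC_e^\pm$ comes from a $K_e$-invariant Boolean algebra of clopen sets. Such an algebra has an invariant nested generating set \cite{Bo2}, which spans it together with the constants. If $K_e$ is not cyclic, finitely many orbits of these sets define a minimal free splitting of $K_e$ without redundant vertices. So the number of orbits is bounded, and $\CC_e^\pm$ is a finitely generated module. This is also clear when $K_e$ is cyclic. Therefore the image $D_e$ of $\CC_e$ in $D$ is a finitely presented $kK_e$-module. The module $D_v=\sum_{e\ni v}D_e$ is the quotient of $\bigoplus_{e\ni v}D_e$ by the image of $\CC_v$, so it is finitely presented over $kK_v$. The preimages $\MM_e\subseteq\MM_v$ of these modules in $\MM$ are finitely presented too, and $\MM$ is the tree product of the $\MM_v$ along the $\MM_e$.

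Choose a free submodule $P_v\subseteq\MM_v$ of finite index. View its elements as finitely supported vector-valued functions on a Cayley tree of $K_v$. For $e\ni v$, the elements of $P_v\cap\MM_e$ are supported in a $K_e$-cocompact subtree $Z_e$. By (a), distinct subtrees $Z_e$ meet in sets of diameter at most some constant $d$. Choose, equivariantly, submodules $Q_e\subseteq\MM_e$ of finite index with $Q_e\cap M=0$. By residual finiteness we can arrange that, at both endpoints $v$ of $e$, the module $Q_e$ lies in $P_v$ and has no non-zero element whose support has diameter at most $2d$.

We claim that $\MM_f\cap\sum_{e\ni v}Q_e=Q_f$ for each $f\ni v$. Otherwise some non-empty sum of non-zero elements $x_e\in Q_e$, with $e\neq f$, is supported in $Z_f$. Root the Cayley tree in $Z_f$. Choose $e$ so that the convex hull of the support of $x_e$ is as far from the root as possible, and let $u$ be its point nearest to the root. The support of $x_e$ has a point $p$ at distance more than $d$ from $u$. This point lies in $Z_f$ or in the support of another term $x_{e'}$. Then $[u,p]$ lies in $Z_f$ or in $Z_{e'}$, as well as in $Z_e$. This contradiction proves the claim.

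The module $\MM_v/\sum Q_e$ is finitely presented, so it has a finite quotient $\Phi_v$ in which the finite modules $\MM_e/Q_e$ embed. Take a finite quotient $\Gamma$ of $K$ through which all the actions on the $\Phi_v$ factor. Embed each $\Phi_v$, as a $K_v$-module, in $(k\Gamma)^n$ for a common $n$. Over the image of $K_e$ in $\Gamma$ the module $(k\Gamma)^n$ is injective, so the two embeddings of $\MM_e/Q_e$ differ by an automorphism. Gluing the copies of $(k\Gamma)^n$ by these automorphisms gives a finite $kK$-module. It receives a map from $\MM$ that is injective on $M$.
\end{proof}

\section{Groups with the same finite quotients}\label{sec:genus}

\begin{prop}\label{prop:genus}
Let $G\in\LL$, and let $H$ be a finitely generated residually finite group with $\wh H\cong\wh G$. Then $H\in\LL$.
\end{prop}

\begin{proof}
Write $\Pi=\wh G=\wh H$. We may assume that $G$ is infinite, splits as in Lemma~\ref{lem:abs}, and is a virtual retract of a right angled Artin group. Let $\chi_i\colon G\to\Z$ equal $\omega_v$ at the vertices lying over the $i$-th corner of the triangle, and vanish on the other vertex groups. If $G'\leqslant G$ has finite index and $M$ is a finite $kG'$-module, then
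\begin{equation}\label{eq:three}
H_2(G';M\otimes z_1^{\chi_1}z_2^{\chi_2}z_3^{\chi_3})=0\quad\text{unless $z_1,z_2,z_3$ all lie in a finite subset of $\bar k$,}
\end{equation}
where the subset depends on $G'$ and $M$. Indeed, suppose that $z_i$ avoids a suitable finite set. By (c), an element of the kernel \eqref{eq:MV} vanishes on the edges at the $i$-th corner. By (b), it then vanishes on the remaining edges.

For an open normal subgroup $U\leqslant\Pi$ put $H_0=H\cap U$, and let $H_{j+1}$ be the kernel of $H_j\to A(H_j)\otimes\Z/(j+2)!$. Put $P=\bigcap H_j$ and $L=L_U=H/P$. Then $H_0/P$ is RFRS and $A(H_j/P)=A(H_j)$. As $U$ decreases, the subgroups $P$ decrease and have trivial intersection.

\claim{I} $L_U$ is torsion-free for arbitrarily small $U$.

We follow an argument of Schreve \cite{Sc}. A right angled Artin group has the form $F(\Omega)\rtimes A'$, where $A'$ is a smaller such group and permutes the basis $\Omega$. Any homomorphism to a finite group factors through $F(\Omega_0)/[R,R]\rtimes A'$, with $\Omega_0$ finite and $R$ normal of finite index in $F(\Omega_0)$. By induction it factors through a torsion-free virtually abelian group, and such a group has torsion-free completion. Hence arbitrarily small $U$ are preimages of abelian subgroups in torsion-free quotients of $\Pi$. Such a quotient kills $P$. So an element of finite order in $L$ lies in $H_0/P$, and is trivial.

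From now on $U$ is as in Claim I. Let $P\leqslant H'\leqslant H_0$ with $H'$ of finite index, and put $L'=H'/P$ and $A=A(L')$. For a character $\psi$ of $A$ of odd order, let $R=\Z_2[\psi][[A\otimes\Z_2]]$, on which $a\in A$ acts by $\psi(a)a$. This is a regular local ring. Let $\Al_\psi(L')=R\otimes I_{L'}$ be the Alexander module, formed with the integral augmentation ideal, and write $dg$ for the image of $g-1$.

\claim{II} the $R$-module $\Al_\psi(L')$ is reflexive, and $H_1(H';k)=H_1(L';k)$.

Put $G'=G\cap\ol{H'}$. The module $R\otimes I_{H'}$ depends only on $\ol{H'}$, so it equals $R\otimes I_{G'}$. The latter is the cokernel of the second boundary map of a finite aspherical presentation of $G'$. Each $\chi_i$ is a $\Z_2$-combination of homomorphisms $H\to\Z$, so it factors through $A\otimes\Z_2$. Together the $\chi_i$ give a local homomorphism from $R$ to a power series ring in three variables over a finite field. By \eqref{eq:three}, the maximal minors of the boundary map generate an ideal of finite codimension there. By Serre's intersection inequality, every prime of $R$ containing these minors has height at least $3$. Thus $R\otimes I_{H'}$ has rank $1-e(G')$, has projective dimension at most one, and is free in codimension two. It is therefore reflexive.

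The module $\Al_\psi(L')$ is a quotient of it. We have $b_1(H_j/P)=b_1(G\cap\ol{H_j})\geq-|H:H_j|\,e(G)$. So (D1) shows that $\Al_\psi(L')$ has rank at least $1+b_1^{(2)}(L')\geq1-e(G')$. Hence the two modules are equal. For the second assertion, take $\psi=1$ and reduce modulo the maximal ideal.

\claim{III} $L\in\LL$.

Otherwise Lemma~\ref{lem:fib} provides a subgroup $V\leqslant H_0/P$ of finite index, a map $\chi\colon V\to\Z$, and a subgroup $B=B_0\rtimes\langle s\rangle$. Here $B_0\leqslant\ker\chi$ is non-trivial and finitely generated, and $\chi(s)\neq0$. Let $(V_i)$ be an RFRS chain of $V$.

Suppose that $1\neq g\in[B,B]$, and take the first $i$ for which $g$ is non-trivial in $A(V_i)$. Then $i\geq1$. Since $B_0$ is finitely generated, $B\cap V_{i-1}$ spans a submodule of rank one in $\Al_\psi(V_{i-1})$. This submodule is torsion-free, so the map $db\mapsto b-1$ embeds it in $R$. Hence $dg=0$ for every $\psi$. It follows that $g-1$ vanishes in $\Z_2[V_{i-1}/V_i]\otimes I_{V_{i-1}}$, which contains $H_1(V_i;\Z_2)$. This contradicts the choice of $i$.

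So $B$ is abelian. Then some $V_i$ contains commuting elements $a,b$ that are independent in $A(V_i)$. In $\Al_1(V_i)$ we have $(1-b)\,da=(1-a)\,db$. The elements $1-a$ and $1-b$ of $R$ are coprime, so reflexivity makes $da$ divisible by $1-a$. Thus $a$ vanishes in $H_1(V_i;\Z_2)$, again a contradiction.

\claim{IV} there is an epimorphism $\xi\colon H\to\Z$ whose kernel $N$ has the following property. Every ascending union of subgroups of $N$ of bounded rank is a finitely generated free group, and embeds in $L_U$ for small $U$.

Let $\Theta$ be the matrix of the isomorphism $A(G)\otimes\Z_2\to A(H)\otimes\Z_2$. As $\det\Theta\neq0$, there is a $\Q$-linear map $\sigma\colon\Q_2\to\Q$ for which $\sigma(\Theta)$ is invertible. Choose $\xi$ so that $\xi\sigma(\Theta)$ is a non-zero multiple of $\chi_1$; if $\chi_1=0$, choose any $\xi$. Extend $\xi$ to $\Pi\to\Z_2$. Then $\chi_1$ factors through $\xi|_G$. By \eqref{eq:three} and specialization, $H_2(G;M\otimes\KK_\xi)=0$ for all finite $M$. By Lemma~\ref{lem:lim}, $H_2(\Delta;k)=0$ for every closed $\Delta\leqslant\ker\xi$.

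By Claim II, the kernel of $\Pi\to\wh L$ has trivial first homology with coefficients in $k$. So the same vanishing holds for the closed subgroups of the kernel of $\xi$ in $\wh L$. By Lemma~\ref{lem:end}, the image of $N$ in $L$ has no finitely generated one-ended subgroup. Thus it is locally free.

Now let $E\leqslant N$ be an ascending union of $n$-generated subgroups. Ascending chains of free quasiconvex subgroups of bounded rank in a hyperbolic group stabilize \cite{KL}. So the image of $E$ in each $L_U$ is free of rank at most $n$. As $U$ decreases, the epimorphisms between these images are eventually isomorphisms. The claim follows.

\claim{V} $H$ is an HNN-extension of a finitely generated subgroup $F\leqslant N$ along a finitely generated subgroup $E$.

Choose $t$ with $\xi(t)=1$. The group $N$ is locally free, and $\mathcal I=\DD_N\otimes I_N$ is a finitely generated module over the Noetherian skew ring $\DD_N[t^{\pm1}]$. It is therefore finitely presented. Take a finite subset of $N$ whose $\langle t\rangle$-conjugates generate $N$. Let $\WW\subseteq\mathcal I$ be the span of the elements $g-1$, for $g$ in sufficiently many consecutive conjugates of this set. Then $\mathcal I$ is the amalgam of the spaces $t^j(\WW+t\WW)$ along the spaces $t^j\WW$. Put
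\[E=\{g\in N\mid g-1\in\WW\},\qquad F=\{g\in N\mid g-1\in\WW+t\WW\}.\]
Apply (D3) in larger and larger finitely generated subgroups of $N$. It shows that $E$ and $F$ are ascending unions of subgroups of bounded rank, and that $I_N\cap\WW=kN\cdot I_E$. By Claim IV, $E$ and $F$ are finitely generated.

Let $\tilde N$ be the amalgam of the groups $t^jFt^{-j}$ along the groups $t^jEt^{-j}$. Then $kN\otimes I_{\tilde N}$ is the corresponding amalgam of left ideals of $kN$. Build this amalgam and $\mathcal I$ by adding one term at a time. The equality $I_N\cap\WW=kN\cdot I_E$ shows that the successive quotients of the first embed in those of the second. So $kN\otimes I_{\tilde N}\to I_N$ is injective. The kernel of $\tilde N\to N$ acts freely on a tree, so it is free, and by \eqref{eq:fox} it is trivial. This proves Claim V.

\smallskip
Finally, choose $U$ so that $F$ embeds in $L=H/P$. Then $P$ acts freely on the Bass--Serre tree $T$ of Claim V. If $P\neq1$, the graph $P\backslash T$ contains a circuit. Since $E$ is separable in $L$, the edges of this circuit remain distinct in $H'\backslash T$ for some $H'$ as in Claim II. Then $P$ has non-zero image in $H_1(H';k)$, contradicting Claim II. Hence $H=L\in\LL$.
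\end{proof}

\section{Matching subgroups}\label{sec:match}
In this section $G,H\in\LL$, and their completions are identified: $\Pi=\wh G=\wh H$.

\begin{df}
A finitely generated subgroup $K\leqslant G$ is \textit{matched} if $\ol K$ is conjugate in $\Pi$ to the closure of a finitely generated subgroup of $H$. It is \textit{shared} if $K$ itself is conjugate into $H$.
\end{df}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] An infinite group that is the intersection of finitely many matched subgroups is matched. So is every subgroup commensurable with it.
\item[(b)] Let $J,J'\leqslant H$ be infinite and finitely generated, with $x\ol{J'}x^{-1}\leqslant\ol J$. Then $x\in\ol JH\ol{J'}$. In particular $x\ol{J'}x^{-1}$ is conjugate in $\ol J$ to the closure of a subgroup of $J$, and $x^{-1}\ol Jx$ is the closure of an $H$-conjugate of $J$.
\item[(c)] If $\langle g\rangle$ is infinite and matched, then $g$ is conjugate to $h^\lambda$ with $h\in H$ and $\lambda\in\wh\Z^\times$. The \emph{exponent} $\lambda$ is determined up to sign.
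\item[(d)] A non-cyclic free subgroup of $\Pi$ lies in $xHx^{-1}$ for at most one coset $xH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (b), (c) and the first assertion of (a) follow directly from Lemma~\ref{lem:dc} and (P1). Finite index subgroups of matched subgroups are matched. If $K_0\lhd K$ has finite index and $\ol{K_0}=\ol J$ with $J\leqslant H$, then $\ol K\subseteq\ol JH\ol J$ by Lemma~\ref{lem:dc}. So $\ol K\cap H$ is dense in $\ol K$, which completes (a).

For (d), suppose that $a,b\in H\cap xHx^{-1}$ generate a free group of rank two. By (P3), $xH=a^\lambda H=b^\mu H$ for some $\lambda,\mu\in\wh\Z$. By (P1), $b^{-\mu}a^\lambda$ lies in $\langle b\rangle\langle a\rangle$, and the closures of $\langle a\rangle$ and $\langle b\rangle$ meet trivially. Hence $\lambda\in\Z$ and $x\in H$.
\end{proof}

\begin{prop}\label{prop:match}
If $K\leqslant G$ is finitely generated and one-ended, then $\ol K$ is conjugate to the closure of a finitely generated one-ended subgroup of $H$.
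\end{prop}

\begin{proof}
By Lemma~\ref{lem:basic}(a) we may assume that both $G$ and $H$ split as in Lemma~\ref{lem:abs}. Put $\Lambda=\ol K$.

\claim{I} for each $x\in\Pi$, the group $J=H\cap x\Lambda x^{-1}$ is the free product of a finitely generated group and a free group.

Let $\chi\colon H\to\Z$ equal $\omega_v$ on every vertex group, and let $H$ act on $k[[\tau]]$ through $(1+\tau)^\chi$. Put $\MM=k[[\Pi/\Lambda]][[\tau]]$. By Lemma~\ref{lem:abs}(c) and passage to the limit, $\bigoplus_{e\ni v}H_1(H_e;\MM)\to H_1(H_v;\MM)$ is injective for each $v$. This holds at both ends of each edge $e$, so by Mayer--Vietoris
\[H_1(H_e;\MM)=H_1(H_e;k[[\Pi/\Lambda]])[[\tau]]\quad\text{embeds in}\quad H_1(H;\MM)=H_1(\Lambda;k[[\tau]]).\]
The last module is finitely generated over $k[[\tau]]$. Hence $H_1(H_e;k[[\Pi/\Lambda]])$ is finite. As $H_e$ is free, this group contains $H_1(H_e;k[H/J])$. So in the induced splitting of $J$ only finitely many edge groups are non-trivial, and they are finitely generated. The vertex groups are free, and the claim follows.

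\claim{II} $H_2(\Lambda;k)$ is spanned by the images of the groups $H_2(\Lambda\cap xHx^{-1};k)$, $x\in\Pi$.

Take $V$ and $\chi\colon\wh V\to\Z_2$ from Lemma~\ref{lem:iso}. Put $H'=H\cap\wh V$ and $N=H'\cap\ker\chi$. The field $\KK_\chi$ contains the domain $k[H'/N]$, so it is flat over it. Hence $H_2(N;k)=H_2(H';k[H'/N])$ spans
\[H_2(H';\KK_\chi)=H_2(V;\KK_\chi)=H_2(\Lambda;k)\otimes\KK_\chi.\]
By Grushko's theorem, $H_2(N;k)$ is spanned by classes coming from finitely generated one-ended subgroups $J\leqslant N$. Conjugation in $\wh V$ multiplies such a class by a unit of $\KK_\chi$. So it is enough to show that every such $J$ is conjugate into $\Lambda$ in $\wh V$.

For an open subgroup $\Delta\leqslant\ol J$, Lemma~\ref{lem:iso} gives $H_2(\Delta;k)=H_2(K;k[[\wh V/\Delta]])$. A continuous function $f\colon\Lambda\backslash\wh V\to k$ is invariant under all small $\Delta$, and multiplication by $f$ is then a $K$-endomorphism of $k[[\wh V/\Delta]]$. These maps commute with transfer. So $f$ acts on $\JJ(J)$, commuting with an open subgroup of $\ol J$. By Lemma~\ref{lem:end} it acts as a scalar. We obtain a $\ol J$-invariant ring homomorphism from the ring of all such functions to $k$. It is evaluation at a point of $\Lambda\backslash\wh V$, and $J$ fixes this point, as required.

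\smallskip
Claim II also holds for every open subgroup $\Lambda_0\leqslant\Lambda$. It says that the map
\[H_2(H;k[\Pi/\Lambda_0])\longrightarrow H_2(H;k[[\Pi/\Lambda_0]])=H_2(\Lambda_0;k)\]
is onto. This map is injective because $H$ has dimension at most two. For each double coset $\Lambda xH$, take representatives $J$ of the one-ended Grushko factors of $\Lambda\cap xHx^{-1}$; they exist and are finitely generated by Claim I. Let $\Omega$ be the disjoint union of all the sets $\Lambda/J$. By Shapiro's lemma,
\[H_2(\Lambda_0;k)=\textstyle\bigoplus_{\omega\in\Lambda_0\backslash\Omega}H_2(\operatorname{Stab}_{\Lambda_0}(\omega);k),\]
compatibly with transfer and conjugation. So each $\Lambda_0$-orbit in $\Omega$ defines an idempotent endomorphism of $\JJ(K)$ that commutes with $\Lambda_0$. These idempotents are orthogonal, and they are non-zero by Lemma~\ref{lem:end} applied to $J$. By the same lemma applied to $K$, there is exactly one orbit. Thus $\Omega=\Lambda/J$ and $\Lambda_0J=\Lambda$ for every $\Lambda_0$. This means that $\Lambda=\ol J$.
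\end{proof}

\begin{lemma}\label{lem:free}
Let $B\leqslant G$ be a finitely generated non-cyclic free group. If all finitely generated subgroups of $B$ are matched, then $B$ is shared.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:end}, a finitely generated subgroup of $H$ with free profinite completion is free. So we may assume that $\ol B=\ol J$ with $J\leqslant H$ free.

Let $a,b\in B$ be non-commuting. Up to conjugacy, $\ol{\langle a,b\rangle}=\ol{J_1}$ with $J_1$ free of rank two. By Lemma~\ref{lem:basic}(b), each element of $\langle a,b\rangle$ is conjugate in $\ol{J_1}$ to a unit power of an element of $J_1$. The relation between $a$, $b$ and $ab$ in the abelianization shows that they have the same exponent. So all non-trivial elements of $B$ have the same exponent $\pm\lambda$. Modulo the third term of the lower central series of $\ol{J_1}$, the commutator $[a,b]$ is $\pm\lambda^2$ times a generator. It is also an integer multiple of $\lambda$ times that generator. Hence $\lambda=\pm1$, and every element of $B$ is conjugate into $J$.

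Let $\wh T$ be the profinite Cayley tree of $\wh J$; its path components correspond to the cosets of $J$. For $1\neq g\in B$, let $|g|$ be the cyclic length of a conjugate of $g$ in $J$. Let $\ell_g\subseteq\wh T$ be the corresponding translate of the closure of the axis of that conjugate. It is an inverse limit of circles, and $g$ moves its vertices a finite distance.

Send the basis of $J$ to conjugates of $\operatorname{diag}(z,z^{-1})$ by elements of $\mathrm{SL}_2(\Z)$, chosen so that all the eigenlines are distinct. This representation extends to $\wh J$, over the profinite completion of $\Z[z^{\pm1}]$. The trace of $g\in B$ is a Laurent polynomial of degree $|g|$. The Cayley--Hamilton identity now gives
\begin{equation}\label{eq:len}
|a^nb^n|\leq n|a|+n|b|+|ab|\qquad(n\geq1).
\end{equation}
In a deep finite regular cover of the rose, $\ell_a$ and $\ell_b$ map onto embedded circles. For suitable $n$, the element $a^nb^n$ is represented in this cover by a loop of length $|a^nb^n|$. Its homology class is the sum of two cycles supported on these circles, of total lengths $n|a|$ and $n|b|$. By \eqref{eq:len}, the circles are at distance at most $|ab|$. By compactness, some finite path $\beta_{ab}$ in $\wh T$ joins $\ell_a$ to $\ell_b$.

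Let $c\in B$ commute with neither $a$ nor $b$. The subtrees $\ell_a\cup\beta_{ab}\cup\ell_b\cup\beta_{bc}$ and $\ell_c\cup\beta_{ca}$ have connected intersection. This intersection is finite, because distinct axes meet in a proper closed connected subgraph of an inverse limit of circles. Hence $\beta_{bc}$ and $\beta_{ca}$ lie in one path component. By symmetry so does $\beta_{ab}$. Thus $c$ preserves the path component of $\beta_{ab}$. Such elements $c$ generate $B$, so $B$ lies in a conjugate of $J$.
\end{proof}

\section{One-ended subgroups of rigid groups}\label{sec:supply}
Let $R\in\LL$ be torsion-free and non-cyclic, with a finite malnormal family of infinite cyclic subgroups, possibly empty. Their conjugates are called \textit{peripheral}. Assume that $R$ is \textit{rigid}: it has no splitting over a trivial or cyclic subgroup relative to the family, and it is not a surface group with its boundary subgroups. A non-cyclic finitely generated subgroup of $R$ is \textit{relatively one-ended} if it has no free splitting relative to its intersections with the peripheral subgroups.

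For free $R$, part (a) of the next proposition is due to Wilton \cite{Wil1}. The idea of avoiding sparse obstacles in the boundary, one scale at a time, is familiar from \cite{MS}.

\begin{prop}\label{prop:supply}
\begin{enumerate}
\item[(a)] Every sufficiently deep finite index normal subgroup of $R$ is freely indecomposable relative to its peripheral subgroups with any one conjugacy class omitted.
\item[(b)] Every non-cyclic finitely generated subgroup $B\leqslant R$ is commensurable with the intersection of finitely many relatively one-ended subgroups.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $R$ is the fundamental group of a compact special cube complex, with universal cover $X$. Let $Y$ be the Bowditch boundary. It is obtained from $\partial R$ by identifying the two ends of each peripheral axis, and it is the boundary of the cusped space obtained by attaching horoballs along these axes. Write $\partial_Y$ for limit sets in $Y$.

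The space $Y$ is a Peano continuum without cut points, and all its local cut points are parabolic; see \cite{Ha} and \cite[Lemma~6.2]{HrW}. For a parabolic point $q$, the space $Y\setminus\{q\}$ has two ends, which we call the \textit{sides} of $q$. There are no cut pairs either. Indeed, $\{q,y\}$ is a cut pair exactly when $y$ separates the sides of $q$. So forming a cut pair is a transitive relation on distinct points, and its classes are closed. A non-trivial class would consist of parabolic points and be invariant under their stabilizers. It would be countable, compact and perfect, which is impossible.

We will use the following way of making detours.

\smallskip
\noindent$(*)$ \textit{Let $\Omega\subseteq Y$ be open and connected, let $\xi\in\Omega$ not be a cut point of $\Omega$, and let $Z\subseteq\Omega$ be compact. Let $O_1$ lie in a small enough neighbourhood of $\xi$, and $O_2$ in a small enough neighbourhood of $Y\setminus\Omega$. If two points of $Z$ are joined by a path missing $O_1$, then they are joined by a path missing $O_1\cup O_2$.}
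\smallskip

To see this, take a compact neighbourhood $C\subseteq\Omega$ of $\xi$. Take a compact path connected subset of $\Omega\setminus\{\xi\}$ containing $Z\setminus C$ and the frontier of $C$. Reroute the path through this subset, between its first and last visits to the complement of the interior of $C$. The case $\Omega=Y\setminus\{q\}$ gives:

\smallskip
\noindent$(**)$ \textit{If closed sets $O_n$ converge to a point other than the parabolic point $q$, then for large $n$ the point $q$ does not separate its component of $Y\setminus O_n$.}
\smallskip

We prove (a). An edge of a free splitting would divide $\partial R$ into two clopen sets. Only finitely many peripheral axes have ends in both, and they belong to the omitted class. So $Y$ would be disconnected by finitely many parabolic points, whose horoballs are pairwise far apart if the subgroup is deep. Remove these points in order of the distance of their horoballs from a base point. Seen from the nearest point of the current horoball, all the earlier points lie close to the direction of the base point, which is bounded away from the current point. By cocompactness and $(**)$, no step disconnects $Y$. This proves (a).

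For (b) we may assume that $B$ has infinite index. Let $X_B\subseteq X$ be a convex subcomplex on which $B$ acts cocompactly. For a hyperplane $\hh$, let $\Phi(\hh)$ be the intersection of the limit sets in $Y$ of its two half-spaces. Let $\Psi(\hh)$ be the union of $\Phi(\hh)$ and the cut points of the components of $Y\setminus\Phi(\hh)$.

\claim{I} the axes of the parabolic points in $\Psi(\hh)$ pass within bounded distance of $\hh$. The set $\Psi(\hh)$ is closed, and the components of its complement have no cut points.

Suppose that $\hh_n$ moves away from the axis of $q$. After translating by the stabilizer of $q$ and passing to a subsequence, $\Phi(\hh_n)$ converges to a point other than $q$. So the first assertion follows from $(**)$. It implies that $\Psi(\hh)\setminus\Phi(\hh)$ accumulates only in $\partial_Y\hh$, so $\Psi(\hh)$ is closed. If $q\notin\Psi(\hh)$ is parabolic, its sides are joined by an arc missing $\Phi(\hh)\cup\{q\}$. The arc meets finitely many points of $\Psi(\hh)$. It enters and leaves each of them by the same side, since it closes up through $q$ to a circle. So it can be pushed off these points, and $q$ is not a cut point.

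\smallskip
There is a constant $\rho$ such that $\partial_YB$ lies in one component of $Y\setminus\Psi(\hh)$ whenever $d(\hh,X_B)\geq\rho$. Indeed, as this distance grows, $\Psi(\hh)$ subconverges modulo $B$ to a point outside $\partial_YB$, and $Y$ has no cut points.

Fix $\hh$ with $d(\hh,X_B)\geq\rho$. Let $Q$ be the union of $\hh$ and the horoballs at the parabolic points of $\Psi(\hh)$. This set is quasiconvex in the cusped space, and $\partial_YQ=\Psi(\hh)$. For $U\leqslant R$, call the components of $UQ$ \textit{clusters}. For every $n$ there is a finite index subgroup $U$ such that:
\begin{enumerate}
\item[(i)] all $U$-translates of $\hh$ are at distance at least $\rho$ from $X_B$;
\item[(ii)] each ball of radius $n$ in the cusped space meets $UQ$ inside a single translate of $Q$, and the clusters are quasiconvex with a constant independent of $n$.
\end{enumerate}
To find $U$, intersect a deep finite index normal subgroup of $R$ with $B$, with the stabilizer of $\hh$, and with the stabilizers of the horoballs in $Q$. These intersections generate a finitely generated subgroup. It satisfies (i) and (ii) by the usual ping-pong argument \cite{MP}. It is separable, so some finite index subgroup containing it satisfies them too.

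\claim{II} if $n$ is large, the limit sets of finitely many clusters neither meet nor separate $\partial_YB$.

Order the clusters by their distance from a point $x_0\in X_B$. Suppose that the claim fails for a sequence $n\to\infty$, and for each $n$ take the first cluster at which it fails. Translate by $R$ so that the point of this cluster nearest to $x_0$ stays in a compact set, and pass to a subsequence. By (ii) the clusters converge to a translate of $Q$ or to a single horoball. So their limit sets accumulate only in a set $\Psi$, which is a translate of $\Psi(\hh)$ or a parabolic point. No component of $Y\setminus\Psi$ has a cut point.

The translates of $X_B$ are either constant or leave every compact set. In the first case their limit set lies in one component of $Y\setminus\Psi$, by (i). If the translates of $x_0$ stay bounded, there are no earlier clusters, and we already have a contradiction. Otherwise they converge to a point $\xi$, and $\xi\notin\Psi$ by the choice of nearest points. The earlier clusters are uniformly quasiconvex, far away, and no farther from $x_0$ than the current one. So their limit sets converge to $\xi$. The translates of $\partial_YB$ either converge to $\xi$, or are constant and contain $\xi$. Now $(*)$, applied to the component of $Y\setminus\Psi$ containing $\xi$, contradicts the choice of the cluster.

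\smallskip
Fix such a subgroup $U$. Let $X_\hh$ be the component of $X\setminus U\hh$ containing $X_B$, and let $A$ be its stabilizer in $U$. Remove the limit sets of the clusters one by one, and take the closure of the component containing $\partial_YB$. By Claim II these closures decrease to a continuum containing $\partial_YB$. A point outside $\partial_YA$ has a neighbourhood covered by the limit sets of at most two half-spaces cut off from $X_\hh$. So the continuum lies in $\partial_YA$. An edge of a relative free splitting of $A$ divides $\partial_YA$ into two clopen sets. Hence $B\cap U$ is elliptic in all such splittings, and it lies in a relatively one-ended free factor $K_\hh$ of $A$.

Finitely many $B$-orbits of hyperplanes at distance at least $\rho$ from $X_B$ cut out a bounded neighbourhood of $X_B$. Take $K_\hh$ for a representative of each orbit, together with its finitely many $B$-conjugates. The intersection of these groups contains a finite index subgroup of $B$. It also preserves a non-empty subset of a bounded neighbourhood of $X_B$. So it is commensurable with $B$.
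\end{proof}

\section{Proofs}\label{sec:proofs}
Let $G\in\LL$ be one-ended and not virtually a surface group, and let $T$ be its JSJ tree \cite{Bo1}. The same tree serves for all finite index subgroups. After subdivision, every edge joins a vertex with two-ended stabilizer to a \textit{rigid} vertex or to a \textit{surface} (maximal hanging Fuchsian) vertex. A two-ended vertex is either \textit{branching}, that is, of valence at least three, or it has valence two and a rigid neighbour.

\begin{lemma}\label{lem:jsj}
Such a group $G$ has a finitely generated one-ended subgroup of infinite index. If $H\in\LL$ and $\wh H=\wh G$, then all vertex and edge stabilizers of $T$ are matched, and the rigid ones are shared.
\end{lemma}

\begin{proof}
We use a gluing construction modelled on \cite{Wil1}. Let $G'\lhd G$ be a deep torsion-free subgroup of finite index, and let $\mathbb G$ be the graph of groups $G'\backslash T$. We may assume that the two-ended vertex groups of $\mathbb G$ equal their incident edge groups, and that Proposition~\ref{prop:supply}(a) holds at its rigid vertices. For an edge $e$ at a rigid or branching vertex $v$, a \textit{cap} is a copy of $\mathbb G$ in which $e$ has been detached from $v$. We build connected graphs of groups that immerse in $\mathbb G$, in three ways.
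\begin{enumerate}
\item Start with a relatively one-ended subgroup of a rigid vertex group. Attach a cap to each of its conjugacy classes of peripheral subgroups.
\item Start with a branching vertex, and attach caps along two of its edges.
\item Start with a surface vertex, and attach a separate two-ended vertex to each of its edges. At a branching vertex, continue with a cap along one further edge. At any other, continue into the rigid neighbour with a relatively one-ended subgroup containing the edge group, and cap its other peripheral classes.
\end{enumerate}
Only finitely many relatively one-ended subgroups are used at a time. We choose them first and then intersect them with $G'$. So we can assume that their peripheral subgroups are full edge groups of $\mathbb G$.

In each construction, every cyclic vertex has valence at least two, and every other vertex group is freely indecomposable relative to its edge groups. So the fundamental group is one-ended \cite[Thm.~18]{Wil1}, and by Proposition~\ref{prop:match} it is matched. It preserves a subtree of $T$, and an intersection of such subgroups preserves the intersection of their subtrees.

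Let $B$ be a non-cyclic finitely generated free subgroup of a rigid vertex group $G_v$ that meets the edge groups trivially. Apply (1) to the subgroups given by Proposition~\ref{prop:supply}(b). The subtrees meet only in $v$, so the intersection of the resulting groups is commensurable with $B$. By Lemma~\ref{lem:basic}(a), $B$ is matched. The same holds for its non-cyclic finitely generated subgroups, and hence, by intersecting, for its cyclic subgroups. By Lemma~\ref{lem:free}, $B\leqslant xHx^{-1}$ for some $x$. For $r\in G_v$, high powers of elements of $B$ and $rBr^{-1}$ generate another subgroup of the same kind as $B$, which meets both of them in non-cyclic subgroups. By Lemma~\ref{lem:basic}(d), $rxH=xH$. So $G_v$ is shared.

At a branching vertex, apply (2) to the three pairs among three of its edges. The subtrees meet only in that vertex, so its stabilizer is matched. Every other two-ended vertex has a rigid neighbour. Hence all two-ended vertex groups and all edge groups are matched.

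At a surface vertex apply (3), varying the choices. Use two different continuations at each branching neighbour. At each rigid vertex use finitely many subgroups whose intersection is commensurable with the edge group. These exist by Proposition~\ref{prop:supply}(b), since the edge group is commensurable with an intersection of two non-cyclic free subgroups. The subtrees meet in a bounded tree centred at the surface vertex, so its stabilizer is matched.

Finally, $T$ has a rigid or a branching vertex, and the intersections obtained there have infinite index. So one of the one-ended subgroups above has infinite index.
\end{proof}

\begin{prop}\label{prop:one}
Let $G\in\LL$ be one-ended, and suppose that its non-trivial elements of finite order have finite centralizers. Then $G$ is profinitely rigid.
\end{prop}

\begin{proof}
Let $H$ be finitely generated and residually finite, with $\Pi=\wh G=\wh H$. By Propositions~\ref{prop:genus} and~\ref{prop:match}, $H$ lies in $\LL$ and is one-ended. By (P3) it satisfies the same condition on centralizers. So in both groups every two-ended subgroup is cyclic or dihedral, and every Fuchsian subgroup is the group of an orbifold whose only singularities are cone points.

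Suppose that two such orbifold groups have the same completion, and that their boundary subgroups correspond. Then the orbifolds are homeomorphic. Indeed, the cone groups are the centralizers of the elements of prime order, so they correspond by (P3). Killing the cone and boundary subgroups shows that the underlying closed surfaces have the same first homology.

\smallskip\noindent\emph{Case 1:} $G$ is virtually a surface group. By Proposition~\ref{prop:match}, $H$ has no finitely generated one-ended subgroup of infinite index. By Lemma~\ref{lem:jsj}, $H$ is virtually a surface group. So both groups are orbifold groups, and they are isomorphic by the previous paragraph.

\smallskip\noindent\emph{Case 2:} $G$ is not virtually a surface group. Let $\wh T$ be the standard profinite tree associated with $T$. Let $T'$ be the set of its vertices and edges whose stabilizers are closures of finitely generated subgroups of $H$. By Lemmas~\ref{lem:jsj} and~\ref{lem:basic}(b), $T'$ is a subgraph, and it meets each $\Pi$-orbit in exactly one $H$-orbit. Thus $H\backslash T'=G\backslash T$.

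Let $T''$ be a component of $T'$. It is a tree, and its stabilizer $H''$ in $H$ is finitely generated. Sending $yT''$ to $y\ol{H''}$ defines a continuous map $\wh T\to\Pi/\ol{H''}$ that is constant on edges. As $\wh T$ is connected, $H''$ is dense, and so $H''=H$ by (P1). Hence $G$ and $H$ split over the same graph, and corresponding vertex and edge groups have the same completions, compatibly up to conjugacy.

Let $v$ be a surface vertex, and pass for a moment to torsion-free subgroups of finite index. The doubles of $G_v$ and $H_v$ along their edge groups are residually finite and have isomorphic completions. The first is a closed surface group, so by Case~1 the second is too. Cyclic splittings of surface groups are dual to systems of curves. So $H_v$ is an orbifold group whose boundary subgroups are its edge groups, and the two orbifolds at $v$ are homeomorphic.

The elements of infinite order in an edge group have an exponent, by Lemma~\ref{lem:basic}(c). It is the same for all edges at a two-ended vertex, and it is $\pm1$ at a rigid vertex. It is also the same for all edges at a surface vertex. Indeed, in an orientable surface cover the boundary classes satisfy just one linear relation, with coefficients $\pm1$, and this holds for both $G_v$ and $H_v$. So there is a single exponent $\pm\lambda$. We take $\lambda=1$ if there is a rigid vertex.

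We now define isomorphisms between corresponding vertex and edge groups. On a two-ended group, use an isomorphism that sends each element $g$ of infinite order to $g^{1/\lambda}$. If $\lambda=1$, we take it to be a conjugation in the common completion; for dihedral groups this is possible because $\wh\Z=\Z+2\wh\Z$. On a rigid vertex group, use the conjugation provided by Lemma~\ref{lem:jsj}. By Lemma~\ref{lem:basic}(b), it can also be taken in the common completion. On a surface vertex group, use a homeomorphism that sends each boundary element $g$ to a conjugate of $g^{1/\lambda}$. Such a homeomorphism exists because, in the orientable case, the relation between the boundary classes shows that coherent orientations correspond.

For each edge $e$ at a vertex $v$ we have obtained two embeddings $G_e\to H_v$ that are conjugate in $\wh{H_v}$. If $G_e$ is cyclic, they are conjugate in $H_v$ by (P3). If $G_e$ is dihedral, then $e$ has a rigid endpoint and $\lambda=1$. By (P3) we can make the two embeddings agree on the translations. The conjugator is then $c^\nu$, where $c$ generates their centralizer in $H_v$ and $\nu\in\wh\Z$. It sends a reflection $s$ to $c^{2\nu}s\in H_v$, so $\nu\in\Z$. Thus the two graphs of groups are isomorphic, and $G\cong H$.
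\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $G=G_1*F$, where $F$ is free and $G_1$ is finite cyclic or one-ended. Let $H$ be finitely generated and residually finite, with $\Pi=\wh G=\wh H$. By Proposition~\ref{prop:genus}, $H\in\LL$. The free profinite factor $\ol{G_1}$ is malnormal in $\Pi$ and contains a conjugate of every finite subgroup \cite{Ri}.

After conjugating, $\ol{G_1}=\ol{H_1}$ for some $H_1\leqslant H$ with $H_1\cong G_1$. If $G_1$ is finite, this follows from (P3), since $G_1$ is the centralizer of an element of prime order. If $G_1$ is one-ended, it follows from Propositions~\ref{prop:match} and~\ref{prop:one}.

Let $H$ act cocompactly on a tree with finite edge stabilizers and with finite or one-ended vertex stabilizers. Each non-trivial stabilizer lies in a unique $\Pi$-conjugate of $\ol{H_1}$; for the one-ended stabilizers this uses Proposition~\ref{prop:match}. This conjugate is in fact an $H$-conjugate. For a one-ended stabilizer that follows from Lemma~\ref{lem:basic}(b). For a finite one it follows from (P3), applied to an element of prime order.

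Now collapse the edges with non-trivial stabilizer. In the resulting tree the non-trivial vertex stabilizers are exactly the conjugates of $H_1$, each occurring once. So $H=H_1*F'$ with $F'$ free. Comparing abelianizations gives $F'\cong F$, and hence $H\cong G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tf}]
Let $H$ be finitely generated and residually finite, with $\wh H=\wh G$. By Proposition~\ref{prop:genus} and (P2), $H$ is a torsion-free member of $\LL$. Write each of $G$ and $H$ as a free product of one-ended groups and a free group. By Proposition~\ref{prop:match}, the closure of each one-ended factor of either group is conjugate into the closure of a one-ended factor of the other. On each side these closures form a malnormal family. So the one-ended factors correspond bijectively and have conjugate closures. By Proposition~\ref{prop:one}, corresponding factors are isomorphic. The abelianizations show that the free factors have the same rank.
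\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A relator of primitivity rank one is a proper power, and then Theorem~\ref{thm:main} applies. The remaining groups are torsion-free. They are locally quasiconvex hyperbolic by \cite{Li}, \cite{Da} and \cite{BW} respectively, and virtually compact special by \cite{Li2,Wise}. So Theorem~\ref{thm:tf} applies.
\end{proof}

\end{document}
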